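\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}\allowdisplaybreaks

\def\le{\leqslant}
\def\ge{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{{\rm i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large\bf Ill-posedness for the planar Navier--Stokes equations\\[1mm] in all supercritical Besov spaces}

\vspace{0.7cm}

\begin{minipage}{13.5cm}
\footnotesize {\bf Abstract.} We show that scaling is the exact threshold for the stability of the rest state of the Navier--Stokes equations in the plane. There are smooth compactly supported data which tend to zero in every $B^s_{p,q}(\R^2)$ with $s<2/p-1$, in particular in $H^{s}$ for all $s<0$ and in $L^p$ for all $p<2$, whose global smooth solutions are unbounded in the sense of distributions at time $1$. In higher dimensions the same holds in the uniformly local versions of these spaces. The cause is an inverse cascade which loses almost no energy: a planar flow whose $L^1$ and $L^2$ norms are initially at most $R$ can keep nearly all of the energy $R^2$ up to time $\exp(R^c)$, while the half-life of such a flow never exceeds $\exp(CR)$. The solutions consist of three concentric polygons of vortices, which are made to expand by small dipoles bouncing between them.
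\end{minipage}
\end{center}

\section{Introduction}\label{sect1}

This paper concerns the dependence on the initial data of smooth solutions of the incompressible Navier--Stokes equations (NS)
\begin{align}\label{NS}
u_t-\Delta u+u\cdot\nabla u+\nabla p=0,\quad {\rm div}\,u=0,\quad u(0,x)=u_0(x),
\end{align}
for $x\in\R^n$, $n\ge2$. All data are real and divergence free. The equations are preserved by $u\mapsto Nu(N^2t,Nx)$. Accordingly the Besov space $B^s_{p,q}$ is called critical if $s=n/p-1$ and supercritical if $s<n/p-1$.

The well-posedness theory for small critical data culminates in the following result, in which $bmo^{-1}$ is the inhomogeneous version of $BMO^{-1}$. It contains $B^s_{p,q}$ whenever $p<\infty$ and $s\ge n/p-1$.

\begin{thm}\label{KT}{\rm (Koch and Tataru \cite{KT})}
If $\|u_0\|_{bmo^{-1}}$ is sufficiently small, then NS has a solution on $[0,1]$ with $t^{1/2}\|u(t)\|_\infty\le C\|u_0\|_{bmo^{-1}}$.
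\end{thm}

For $p=\infty$, Bourgain and Pavlovi\'c \cite{BP} found norm inflation in $\dot B^{-1}_{\infty,\infty}$. Germain \cite{Ge} and Yoneda \cite{Yo} treated $\dot B^{-1}_{\infty,q}$ with $q>2$, and Wang \cite{Wa} proved that the solution map is discontinuous at the origin for $1\le q\le2$ as well. These arguments rest on the transfer from high to low frequencies in the second Picard iterate. Repeated transfers of this kind have since led to arbitrary growth \cite{Pa} and to non-uniqueness \cite{CP,CDP,CLY} at the critical regularity $s=-1$. For norm inflation in supercritical spaces, see Luo \cite{Luo}.

Wang's spaces lie inside $BMO^{-1}$. His solutions therefore do tend to zero, and the inflation reflects the norm in which they are measured. This raises a question that does not depend on any norm for the solution: {\it in which spaces does a small datum produce a small flow?} We say that the origin is {\it stable} in $X$ if $u(1)\to0$ in the sense of distributions whenever $u$ runs through smooth finite energy solutions with $\|u_0\|_X\to0$. Theorem \ref{KT} gives stability in $bmo^{-1}$, and the energy inequality gives it in $L^2$.

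Below these spaces the second iterate gives little guidance. For instance, it is bounded from $H^{-1}$ to distributions, because $\int_0^1\|e^{t\Delta}u_0\|_2^2\,dt\le C\|u_0\|^2_{H^{-1}}$. Nor can one just rescale a given solution, since the rescaled flow dies out long before time $1$. A datum at frequency $N$ which is small in $H^{-\delta}$ has energy at most $N^{2\delta}$. To have an effect at time $1$, this energy must cross $\log N$ octaves and lose only a fraction $O(\delta)$ in each of them. We show that it can.

\begin{thm}\label{main}{\rm (Ill-posedness)}
{\rm (i)} Let $n=2$. There are data $u_0^m\in C_c^\infty$ and a vector field $\varphi\in C_c^\infty$ such that, as $m\to\infty$,
\begin{align}\label{small}
u_0^m\to0\quad\mbox{in } L^p\ (1\le p<2)\ \mbox{ and in }B^s_{p,q}\ (1\le p,q\le\infty,\ s<2/p-1),
\end{align}
while the global smooth solutions $u^m$ of \eqref{NS} satisfy
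\begin{align}\label{large}
\int u^m(1,x)\cdot\varphi(x)\,dx\to\infty .
\end{align}
{\rm (ii)} Let $n\ge3$. There are $u_0^m,\varphi\in C_c^\infty(\R^n)$ such that $u^m$ is smooth on $[0,1]$, \eqref{large} holds, and \eqref{small} holds in the uniformly local versions of the same spaces.
\end{thm}

Together with Theorem \ref{KT}, this settles the question in the plane for $p<\infty$:
\[
\mbox{the origin is stable in }B^s_{p,q}(\R^2)\quad\Longleftrightarrow\quad s\ge 2/p-1 .
\]
In particular, although planar NS is globally regular, no supercritical Besov norm of the datum controls any norm of the solution at time $1$, even for arbitrarily small data. Part (ii) shows that Lemari\'e-Rieusset's a priori estimate in $L^2_{\rm uloc}(\R^3)$ \cite{LR} has no analogue in $L^p_{\rm uloc}$ with $p<2$ or in $H^s_{\rm uloc}$ with $s<0$. Our proof uses an exact rotational symmetry, and it does not decide stability in $H^s(\R^3)$ or on the torus for $s<0$ close to $0$.

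The same solutions give information on the decay of energy. The Fourier splitting method of Schonbek \cite{Sc} and Wiegner \cite{Wi} shows that the energy of a planar flow with datum in $L^1\cap L^2$ decays algebraically. The next theorem says that this decay may set in extremely late.

\begin{thm}\label{life}{\rm (Half-life of the energy)}
Let $n=2$. There are $c,C>0$ with the following properties.

{\rm (i)} For arbitrarily large $R$ there is a smooth datum with $\|u_0\|_1\le\|u_0\|_2=R$ such that
$\|u(t)\|_2\ge(1-R^{-c})R$ for $0\le t\le\exp(R^c)$.

{\rm (ii)} If $R\ge1$ and $\|u_0\|_1,\|u_0\|_2\le R$, then $\|u(t)\|_2\le R/2$ for $t\ge\exp(CR)$.
\end{thm}

For the heat equation the corresponding time is independent of $R$. Part (ii) is a direct application of Fourier splitting, and is included to show that (i) has the right form.

We use $C$ and $c$ for positive constants which may change from line to line, and write $A\lesssim B$ for $A\le CB$ and $A\sim B$ for $A\lesssim B\lesssim A$. The norm of $L^p$ is $\|\cdot\|_p$. With the inhomogeneous dyadic blocks $\triangle_j$, $j\ge0$, the norm of $B^s_{p,q}$ is the $\ell^q$ norm of $2^{js}\|\triangle_jf\|_p$. The norm of $X_{\rm uloc}$ is $\sup_y\|\chi_0(\cdot-y)f\|_X$ for a fixed bump function $\chi_0$. We identify $\R^2$ with $\mathbb C$, so that $x\cdot y={\rm Re}\,x\bar y$, and put
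\[
K(x)=\I x/|x|^2,\qquad G_\tau(x)=(4\pi\tau)^{-1}e^{-|x|^2/4\tau}.
\]

Here is the idea of the proof. We look for a cluster of concentrated vortices with zero total circulation which expands like $\sqrt t$, so that the vortices stay far apart compared with their viscous cores. The centres then follow Kirchhoff's equations
\begin{align}\label{Kir}
\dot z_j=\sum_{k\ne j}\gamma_kK(z_j-z_k),\qquad\mbox{which conserve}\quad H=\sum_{j<k}\gamma_j\gamma_k\log|z_j-z_k| .
\end{align}
A self-similar expansion is impossible, because dilating such a cluster by the factor $e$ lowers $H$ by $\frac12\sum\gamma_j^2$. But for a cluster of about $m$ vortices this amount is $O(m)$, whereas a change of shape can raise $H$ by $cm^2$. So a small change of shape can pay for an expansion by the factor $e^{cm}$. We bring this about by letting tiny dipoles bounce between the vortices along a prescribed itinerary, and all that this requires is a Reynolds number polynomial in $m$.

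The use of a fast messenger, selected by nested intervals of initial conditions, is borrowed from the non-collision singularities of celestial mechanics \cite{MM,Xia}. The motion of three vortices is classical; see Aref \cite{Ar}. The approximation of viscous flows by \eqref{Kir} on bounded time intervals is due to Marchioro \cite{Ma} and Gallay \cite{Ga}. We need it for much longer times, and we combine the iterative confinement argument of \cite{Ma,ISG} with an energy argument in the spirit of \cite{Me}. Inverse energy transfer near a self-similar collapse of point vortices is studied in \cite{Ng}.

Section \ref{sect2} contains the construction and proves Theorem \ref{main} in the plane. Section \ref{sect3} treats higher dimensions. In Section \ref{sect4} we prove Theorem \ref{life} and locate the threshold of stability on a logarithmic scale.

\section{Proof of Theorem \ref{main}: $n=2$}\label{sect2}

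\subsection{The initial data}

We work first with circulations of order one and a small viscosity $\nu$, and we start the clock at $t=1$. Given finitely many points $z_j^0$ and numbers $\gamma_j$, consider
\begin{align}\label{rho}
\partial_t\rho_j+v\cdot\nabla\rho_j=\nu\Delta\rho_j,\qquad v=\sum_j\gamma_jK*\rho_j,\qquad \rho_j(1)=G_\nu(\cdot-z_j^0).
\end{align}
Thus $v$ is the global smooth solution of NS with viscosity $\nu$ and vorticity $2\pi\sum\gamma_j\rho_j$, and each $\rho_j(t)$ is a rapidly decreasing probability density. The centres $z_j(t)=\int x\rho_j\,dx$ depend continuously on $t$ and on the initial points.

Let $m$ be a large integer and
\begin{align}\label{par}
\eps=m^{-A},\qquad M=\eps^{-2},\qquad \nu=M^{-100}.
\end{align}
We write $O_*(X)$ for a quantity bounded by $m^CX$, where $C$ is independent of $m$ and $A$. The constant $A$ is fixed so large that the finitely many factors $m^C$ which occur in this way are at most $\eps^{-1/100}$. The symbol $o(1)$ refers to $m\to\infty$.

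We use $5m$ vortices, namely the images of five points $z_1,z_2,z_3,z_+,z_-$ under the rotations by multiples of $2\pi/m$, with
\[
\gamma_1=1,\quad\gamma_2=-2,\quad\gamma_3=1,\quad\gamma_\pm=\pm1 .
\]
By uniqueness the symmetry persists. The images of $z_1,z_2,z_3$ form three regular polygons and are called {\it vertices}. The pair $z_\pm$ is called {\it the dipole}. At $t=1$ we take
\begin{align}\label{init}
z_1=\sqrt{1/2},\quad z_2=1,\quad z_3=\sqrt{3/2},\quad z_\pm=1-\eps^{1/4}e^{\I\beta}\pm\I\eps/2 .
\end{align}
The only free parameter is $\beta\in[-1,1]$. It will determine the whole itinerary of the dipole. Our aim is the following statement.

\begin{prop}\label{expand}
For every large $m$ there are $\beta$ and $T\ge e^{cm}$ such that, for $1\le t\le T$,
\begin{align}\label{S}
\log t\le M,\qquad M^{-1}\sqrt t\le|z_j(t)-z_k(t)|\le M\sqrt t\quad\mbox{for any two distinct vortices}.
\end{align}
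\end{prop}

\subsection{Estimates on the viscous vortices}

The first lemma holds for any configuration.

\begin{lem}\label{visc}
Let $M$ be large and $\nu=M^{-100}$. Suppose that \eqref{rho} has at most $M$ vortices, that $1\le|\gamma_j|\le2$, and that \eqref{S} holds on $[1,T]$. Then on $[1,T]$,
\begin{align}
&\int|x-z_j|^2\rho_j\,dx\le5\nu t,\qquad \int_{|x-z_j|\ge\nu^{1/6}\sqrt t}\rho_j\,dx\le\nu^{10},\label{conc}\\
&\Big|\dot z_j-\sum_{k\ne j}\gamma_kK(z_j-z_k)\Big|\le M^{-90}t^{-1/2}.\label{ode}
\end{align}
\end{lem}

\pf We use the comparison of concentrations (cf.\ \cite{ALT}): if $E^*$ is the centred disc with the same area as $E$, then
\begin{align}\label{maj}
\int_E\rho_j(t)\,dx\le\int_{E^*}G_{\nu t}\,dx .
\end{align}
This follows by splitting \eqref{rho} into transport and diffusion. Transport preserves measure, and the heat flow preserves the comparison by Riesz's rearrangement inequality \cite{LL}. In particular $\|\rho_j\|_p\le\|G_{\nu t}\|_p$ for $1\le p\le\infty$. We also recall that $\|K*f\|_\infty^2\lesssim\|f\|_1\|f\|_\infty$.

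The inequalities \eqref{conc} are strict at $t=1$. We assume them on $[1,T']\subset[1,T]$, deduce \eqref{ode} there, and then improve them. By continuity this proves the lemma.

{\it Step 1: the centres.} Let $|x-z_k|\ge\frac12M^{-1}\sqrt t$. Expand $K(x-y)$ to first order about $y=z_k$ in the disc $|y-z_k|\le\nu^{1/6}\sqrt t$. Outside this disc $\rho_k$ has mass at most $\nu^{10}$ and first moment at most $C\nu^5\sqrt{\nu t}$, and this part induces a velocity at most $C\nu^{9/2}t^{-1/2}$. Hence
\begin{align}\label{field}
|K*\rho_k(x)-K(x-z_k)|\lesssim M^3\nu t^{-1/2}.
\end{align}
Since $K$ is odd, $\dot z_j=\sum_{k\ne j}\gamma_k\int(K*\rho_k)\rho_j$. Expanding in the same way about $z_j$, we get
\begin{align}\label{ode2}
\Big|\dot z_j-\sum_{k\ne j}\gamma_kK(z_j-z_k)\Big|\lesssim M^4\nu t^{-1/2},\qquad|\dot z_j|\lesssim M^2t^{-1/2}.
\end{align}
This gives \eqref{ode}. It also gives $|\dot H|\lesssim M^7\nu/t$ for the function $H$ in \eqref{Kir}, so that
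\begin{align}\label{Hcons}
|H(t)-H(1)|\lesssim M^8\nu .
\end{align}

{\it Step 2: the tails.} Let $\mu(r)$ be the supremum of $\int_{|x-z_j|\ge r\sqrt t}\rho_j$ over $j$ and $t\le T'$. Fix $j$ and $r\in[\nu^{1/5},\nu^{1/6}]$, and put $R=r\sqrt t$, $y=x-z_j$,
\[
\psi(y)=\sum_{k\ne j}\gamma_k\log|z_j+y-z_k|,\qquad
\Psi(y)=\log|y|+\gamma_j^{-1}\big[\psi(y)-\psi(0)-y\cdot\nabla\psi(0)\big].
\]
For $|y|\le6R$ the bracket is $O(M^3r^2)$, and so are its first two derivatives in $y/R$. By \eqref{ode2} its time derivative at fixed $y$ is $O(M^6r^2/t)$. Let $\chi$ be smooth and nondecreasing, equal to $0$ below $\log3$ and to $1$ above $\log4$. Put $\Phi=\chi(\Psi-\log R)$ for $|y|\le6R$ and $\Phi=1$ elsewhere. The derivatives of $\Phi$ are supported in $2R\le|y|\le5R$, and $|\nabla^k\Phi|\lesssim R^{-k}$ for $k=1,2$. We have
\[
\frac d{dt}\int\Phi\rho_j=\int\big[\partial_t\Phi+(v-\dot z_j)\cdot\nabla\Phi+\nu\Delta\Phi\big]\rho_j,\qquad \partial_t\Phi\le CM^6r^2/t .
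\]
On the support of $\nabla\Phi$, by \eqref{field} and \eqref{ode2},
\[
v-\dot z_j=\gamma_j\I\nabla\Psi+\gamma_j\big(K*\rho_j(x)-K(y)\big)+O(M^4\nu t^{-1/2}),
\]
and the first term is orthogonal to $\nabla\Phi$. Split $\rho_j=\rho'+\rho''$, where $\rho'$ is the part in $|y|<R$. The mass and the first moment of $\rho''$ are at most $5\nu t/R^2$ and $5\nu t/R$. So Taylor's formula gives $|K*\rho'(x)-K(y)|\lesssim\nu t/R^3$ for $|y|\ge2R$. For the remaining part we symmetrize:
\[
\Big|\int\nabla\Phi\cdot(K*\rho'')\rho''\Big|\lesssim\|\nabla^2\Phi\|_\infty\|\rho''\|_1^2\lesssim\nu tR^{-4}\mu(r).
\]
Altogether
\[
\frac d{dt}\int\Phi\rho_j\le C\big(M^6r^2+\nu r^{-4}+M^4\nu r^{-1}\big)\frac{\mu(r)}t\le C\nu^{1/5}\frac{\mu(r)}t .
\]
Since $\log T'\le M$ and $CM\nu^{1/5}\le\nu^{1/6}$, it follows that $\mu(5r)\le e^{-r^2/\nu}+\nu^{1/6}\mu(r)$. One hundred iterations, starting at $r=\nu^{1/5}$, give $\mu(\nu^{1/6})\le\nu^{11}$.

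{\it Step 3: the energy.} Write $G=G_{\nu t}$ and
\[
W(f,g)=\iint\log|x-y|f(x)g(y),\qquad P_f(r)=\iint_{|x-y|<r}f(x)f(y).
\]
Riesz's inequality and \eqref{maj} give $P_{\rho_j}\le P_G$. Therefore
\begin{align}\label{def}
\mathcal D_j:=W(\rho_j,\rho_j)-W(G,G)=\int_0^\infty\big(P_G(r)-P_{\rho_j}(r)\big)\frac{dr}r
\end{align}
has a nonnegative integrand. The energy identity reads
\[
\frac d{dt}\sum_{j,k}\gamma_j\gamma_kW(\rho_j,\rho_k)=4\pi\nu\Big\|\sum_j\gamma_j\rho_j\Big\|_2^2,
\]
and similarly $\frac d{dt}W(G,G)=4\pi\nu\|G\|_2^2$. By \eqref{maj} and \eqref{conc},
\begin{align}\label{enst}
\nu\Big\|\sum_j\gamma_j\rho_j\Big\|_2^2\le\nu\sum_j\gamma_j^2\|G\|_2^2+CM^2\nu^{10}/t .
\end{align}
For $j\ne k$ we have $W(\rho_j,\rho_k)=\log|z_j-z_k|+O(M^2\nu)$. Indeed, on the product of the two small discs we use Taylor's formula. On its complement, which has $\rho_j\otimes\rho_k$-measure at most $2\nu^{10}$, we use the Cauchy--Schwarz inequality and
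\[
\iint\log^2\frac{|x-y|}{|z_j-z_k|}\,\rho_j(x)\rho_k(y)\lesssim\nu^{-1},
\]
which follows from $\log^2a\lesssim a^{-1}+a^2$. Integrating the energy identity and using \eqref{Hcons} and $\mathcal D_j(1)=0$, we obtain $0\le\mathcal D_j\lesssim M^8\nu$.

{\it Step 4: the second moment.} With $R=2\nu^{1/6}\sqrt t$, formula \eqref{def} gives
\[
2\int|x-z_j|^2\rho_j=\int_0^\infty2r(1-P_{\rho_j})\,dr\le8\nu t+2R^2\mathcal D_j+\iint_{|x-y|>R}|x-y|^2\rho_j(x)\rho_j(y).
\]
The middle term is $O(M^8\nu^{1/3}\cdot\nu t)$. Since $\|v\|_\infty\lesssim M(\nu t)^{-1/2}$, differentiating the fourth moment gives $\int|x-z_j|^4\rho_j\lesssim M^4t^2/\nu^2$. By the Cauchy--Schwarz inequality the last term is thus $O(M^2\nu^4t)$. Hence the second moment is at most $\frac92\nu t$. \qed

From now on we work with the centres only, and we use \eqref{ode} and \eqref{Hcons} up to the first time at which \eqref{S} fails. Along the trajectories that we select, all mutual distances will lie between $c\eps\sqrt t$ and $C\sqrt t$, and $\log t\lesssim m$. So that time is never reached. The quantity $\sum\gamma_j|z_j|^2$ is also conserved by \eqref{Kir}. By \eqref{ode} it changes by $O(M^{-88}t)$, whence
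\begin{align}\label{Icons}
|z_1|^2-2|z_2|^2+|z_3|^2+|z_+|^2-|z_-|^2=O(\eps+M^{-88}t).
\end{align}

\subsection{Scattering of a dipole}

Consider \eqref{Kir} for three vortices $z_+,z_-,P$ of strengths $1,-1,\gamma$, where $\gamma\ne0$. Put
\[
\xi=z_+-z_-,\quad\zeta=P-\tfrac12(z_++z_-),\quad {\bf e}=-\I\xi/|\xi|,\quad l=|\xi|,\quad l_\pm=|P-z_\pm| .
\]
For $|\zeta|\ge2|\xi|$ the equations give
\begin{align}\label{free}
\dot\xi=O(|\xi||\zeta|^{-2}),\qquad\dot\zeta=-{\bf e}/|\xi|+O(|\zeta|^{-1}).
\end{align}
So a distant dipole travels in the direction ${\bf e}$ with speed $1/|\xi|$. The conservation of $H$ and of $\sum\gamma_j\gamma_k|z_j-z_k|^2$ says that the numbers $d$ and $\kappa$ defined by
\begin{align}\label{inv}
d=l\,(l_-/l_+)^\gamma,\qquad\kappa d^2=l^2+\gamma(l_-^2-l_+^2)=l^2+2\gamma\,\xi\cdot\zeta
\end{align}
are constant. The number $\kappa$ plays the role of an impact parameter.

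\begin{lem}\label{scat}
For $d=1$ and each $\kappa>1$ there is a solution with $|\zeta|\to\infty$ as $t\to\pm\infty$. Up to a rigid motion, it passes through every configuration with these invariants and with $|\zeta|/|\xi|$ large enough. Its mutual distances are bounded below, locally uniformly in $\kappa$. The total increment $\Theta(\kappa)$ of $\arg{\bf e}$ is continuous in $\kappa$, and $|\Theta(\kappa)|\to\infty$ as $\kappa\downarrow1$.
\end{lem}

\pf After a reflection and a change of sign of all strengths we may assume $\gamma>0$. Let $\mathcal A=\xi\cdot\I\zeta$, which is twice the oriented area of the triangle. Direct computation and Heron's formula give
\begin{align}
&\frac d{dt}l^2=-2\gamma\mathcal A(l_+^{-2}-l_-^{-2}),\qquad\Big|\frac d{dt}l_-^2\Big|=2|\mathcal A|\,|l^{-2}-l_+^{-2}|,\label{shape}\\
&4\mathcal A^2=\big((l_-+l_+)^2-l^2\big)\big(l^2-(l_--l_+)^2\big).\label{heron}
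\end{align}
By \eqref{inv}, $l_+=l_-l^{1/\gamma}$ and $\gamma l_-^2(1-l^{2/\gamma})=\kappa-l^2$. If $|\zeta|/|\xi|$ is large, then $l$ is close to $1$, and so $l<1$ because $\kappa>1$. For $\kappa\ge1$ and $0<l<1$ we have
\[
(l_-\pm l_+)^2=\frac{\kappa-l^2}\gamma\cdot\frac{1\pm l^{1/\gamma}}{1\mp l^{1/\gamma}} .
\]
Since $\gamma(1-l^{1/\gamma})\le(1-l)/l$, the first factor in \eqref{heron} is positive. The second has a positive derivative in $l$, is negative near $0$ and is positive near $1$. So $\mathcal A^2$, as a function of $l$, has exactly one zero $l_0(\kappa)\in(0,1)$, and this zero is simple. By \eqref{shape}, for $\kappa>1$ the length $l$ decreases from $1$ to $l_0$, where $\mathcal A$ changes sign with nonzero speed, and then increases to $1$ again. At both ends $l_-\to\infty$. This is the required solution.

Since $\xi\cdot\zeta$ is bounded, \eqref{free} shows that $\frac d{dt}|\zeta|=\pm1+O(1/R)$ in the region $|\zeta|\ge R$. Hence this region contributes $O(1/R)$ to $\Theta$, uniformly for bounded $\kappa$, and $\Theta$ is continuous.

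Let $\kappa\downarrow1$. In the space of oriented triangles the orbits converge, on bounded sets, to a chain of three arcs. Two of them are given by $l=1$, $l_+=l_-\ge1$, one for each sign of $\mathcal A$. The third is the curve $\kappa=1$, $l_0(1)\le l\le1$, which joins the two equilateral triangles of side $1$. By \eqref{shape} and the simplicity of $l_0(1)$, these two triangles are the only rest points on the chain. So the time spent in $|\zeta|\le R$ outside fixed small neighbourhoods of them stays bounded, while the time spent inside tends to infinity. Both triangles rotate rigidly with angular velocity $\gamma$. Hence $\Theta(\kappa)\to\infty$. \qed

For each of the values $\gamma=1$ and $\gamma=-2$ we fix $1<\kappa_1<\kappa_2$ with
\begin{align}\label{wind}
|\Theta(\kappa_1)-\Theta(\kappa_2)|\ge4\pi .
\end{align}

\subsection{Estimates on one flight}

We return to the $5m$ vortices. Two of the polygons contribute $m\gamma_j\gamma_k\log|z_j^m-z_k^m|$ to $H$, and a single one contributes $\frac12m(m-1)\gamma_j^2\log|z_j|$ plus a constant. When the ratios of the radii are close to those in \eqref{init}, the total contribution of the vertices is therefore $mH_0+{\rm const}+O(e^{-cm})$, together with its scaled derivatives, where
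\[
H_0=\frac m2\log\frac{|z_1|}{|z_3|}-\frac12\log\big(|z_1||z_2|^4|z_3|\big).
\]

We describe a triple $(Z_1,Z_2,Z_3)$ by $J=(J_1,J_3)$ and $\phi=(\phi_1,\phi_3)$, where $J_j=|Z_j|^2/2$ and $\phi_j=\arg(Z_j/Z_2)$. Conversely, in view of \eqref{Icons}, we attach to $(J,\phi)$ the three polygons generated by
\[
r_1e^{\I\phi_1},\quad r_2,\quad r_3e^{\I\phi_3},\qquad r_1=\sqrt{2J_1},\quad r_2=\sqrt{J_1+J_3},\quad r_3=\sqrt{2J_3}.
\]
Put $\tau=\log r_2$ and $\sigma=\log(r_3/r_1)$. Initially $\tau=0$ and $\sigma=\sigma_0:=\frac12\log3$. Let $D(J)$ be the constant multiple of $e^{H_0}$ which equals $\eps$ initially. As $r_1r_3\cosh\sigma=r_2^2$, we have
\begin{align}\label{eta}
D=r_2e^\eta,\qquad\eta=\log\eps-4\tau-w(\sigma)+w(\sigma_0),\qquad w(\sigma)=\frac m2\sigma-\frac12\log\cosh\sigma .
\end{align}
This is the size of the dipole dictated by the conservation of $H$.

Let $c_0,c_1>0$ be the small constants fixed in Lemma \ref{choice} below. A {\it reference state} is a pair $(\bar J,\bar\phi)$ with $L:=r_2\ge1$, $|\sigma-\sigma_0|\le c_1$ and $D=\eps L$. The distance of $(J,\phi)$ from it is $L^{-2}|J-\bar J|+|\phi-\bar\phi|$. A segment $E=PQ$ joining vertices of two different polygons is {\it clear} if, in the reference state, it has distance at least $c_0L/m$ from all other vertices and at least $L/3$ from the origin. Its length is a function $\ell_E(J,\phi)$.

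Put $\varrho=\eps^{1/4}|z_2|$. A {\it family} is a compact interval of values of $\beta$ together with a continuous time $t(\beta)$. For a vertex $P$, define $\zeta$ and $\kappa$ from the triple $z_+,z_-,P$ as above. The family is {\it aimed at $P$} if the following hold at the times $t(\beta)$:
\begin{itemize}
\item[(a)] $|\zeta|=\varrho$, ${\bf e}\cdot\zeta>0$ and $|\xi|\le\eps^{1/2}|z_2|$;
\item[(b)] the range of $\kappa$ over the family is exactly $[\kappa_1,\kappa_2]$;
\item[(c)] $\arg({\bf e}/z_2)$ varies by at most $1$ over the family.
\end{itemize}
The {\it state} of a member of such a family is the pair $(J,\phi)$ obtained after replacing $P$ by $P+\xi/\gamma_P$, and its rotated images accordingly. This point is the centre of vorticity of $P$ and the dipole. By \eqref{init} and \eqref{inv}, a suitable interval of $\beta$ with $t(\beta)=1$ is aimed at $z_2$.

\begin{lem}\label{flight}
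Let a family be aimed at $P$, let all its states be within $m^{-2}$ of one reference state, and let $E=PQ$ be clear. Then a subinterval, with later times, is aimed at $Q$. Between the two times all mutual distances lie in $[c\eps L,CL]$. The elapsed time is $(1+o(1))D\ell_E$, and the state changes by
\begin{align}\label{kick}
\Delta J=-\partial_\phi(D\ell_E)+O_*(\eps^{5/4}L^2),\qquad\Delta\phi=\partial_J(D\ell_E)+O_*(\eps^{5/4}).
\end{align}
\end{lem}

\pf Divide lengths by $L$ and times by $L^2$. By \eqref{S} the error in \eqref{ode} becomes $O(M^{-89})$, which is absorbed in the errors below. When $|\zeta|=\varrho$ we have
\[
H/m=H_0-\log|\xi|+{\rm const}+O_*(|\xi|/\varrho)+O(e^{-cm}).
\]
With \eqref{Hcons}, \eqref{Icons} and (a), this gives first $|\xi|\sim\eps$, and then
\begin{align}\label{size}
|\xi|=D(J)\big(1+O_*(\eps^{3/4})\big),\qquad|z_2|=r_2+O(\eps).
\end{align}

{\it Step 1: the encounter with $P$.} In this step only, we rescale once more so that initially $d=1$. Then $\varrho\sim\eps^{-3/4}$. While $|\zeta|\le\varrho$, all other vortices are at distance at least $c/(m\eps)$ from the triple. They add $O_*(\eps^2)|x-y|$ to the relative velocity of any two of its members $x,y$. During a time $C\eps^{-3/4}$, they therefore change $d$ by $O_*(\eps^{5/4})$ and $\kappa$ by $O_*(\eps^{1/2})$.

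Let $R$ be a large constant. By \eqref{inv}, $\xi\cdot\zeta$ stays bounded. So for $R\le|\zeta|\le\varrho$, the estimates \eqref{free} give
\begin{align}\label{radial}
{\bf e}=\pm\zeta/|\zeta|+O(|\zeta|^{-1}),\qquad\frac d{dt}|\zeta|=\mp1+O(1/R)+o(1),
\end{align}
and $\arg{\bf e}$ changes by $O(1/R)+o(1)$ on crossing this region. For $|\zeta|\le R$ the triple follows the solution of Lemma \ref{scat} up to $o(1)$, by continuous dependence on a bounded time interval, uniformly for $\kappa\in[\kappa_1,\kappa_2]$. Since $R$ is arbitrary, the dipole returns to $|\zeta|=\varrho$ within a time $C\eps^{-3/4}$, and $\arg{\bf e}$ has increased by $\Theta(\kappa)+o(1)$. The exit is transversal, so the exit time is continuous in $\beta$.

In the units $L=1$, the encounter lasts $O(\eps^{5/4})$. The interactions inside the triple do not move $P+\xi/\gamma_P$. So this point and the vertices of the other two polygons move by $O_*(\eps^{5/4})$.

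{\it Step 2: aiming.} Let $\vartheta(\beta)$ be a continuous determination of the angle from $Q-P$ to ${\bf e}$ at the exit time. By (b), (c) and \eqref{wind}, its range has length at least $4\pi-2$. Hence there is a subinterval on which, modulo $2\pi$, its range is exactly $[-\eps^{1/3},\eps^{1/3}]$. We restrict $\beta$ to this subinterval.

{\it Step 3: the flight.} As long as the dipole has distance at least $\varrho/2$ from all other vortices, $\dot\xi=O_*(\eps^{-1/2}|\xi|)$, its midpoint has velocity ${\bf e}/|\xi|+O_*(\eps^{-1/4})$, and
\begin{align}\label{drift}
\gamma_j\dot z_j=\I\nabla_{z_j}H_0+O_*(\eps^{1/2}),\qquad j=1,2,3 .
\end{align}
During a time $C\eps$, the vertices thus move by $O_*(\eps)$, and the relative change of $\xi$ is $O_*(\eps^{1/2})$. By \eqref{radial}, the midpoint stays within $O_*(\eps^{1/2})$ of the ray from $P$ in the exit direction. Up to $Q$, this ray is within $C\eps^{1/3}\ll\varrho$ of $E$. As $E$ is clear, the dipole stays at distance at least $c/m$ from the vertices other than $P,Q$ and from its own rotated images.

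Consequently the midpoint crosses the circle of radius $\varrho$ about $Q$, transversally, after a time $D\ell_E(1+O_*(\eps^{1/4}))$. There, with $\zeta$ now referring to $Q$,
\[
\xi\cdot\zeta/|\xi|=-\ell_E\sin\vartheta+O_*(\eps^{1/2}).
\]
By \eqref{inv} the new $\kappa$ is continuous in $\beta$, and it takes values of size $\eps^{-2/3}$ of both signs. We pass to a subinterval on which its range is $[\kappa_1,\kappa_2]$. This gives (a) and (b). Property (c) holds because ${\bf e}$ is within $C\eps^{1/3}$ of the direction ${\bf n}$ of $Q-P$.

{\it Step 4: the new state.} At both ends of the flight, $\xi=\I D{\bf n}+O_*(\eps^{4/3})$ by \eqref{size}. So the departure and the arrival of the dipole change the points which define the state by
\[
\gamma_P\Delta P=-\I D{\bf n}=\I D\nabla_P|P-Q|,\qquad\gamma_Q\Delta Q=\I D{\bf n}=\I D\nabla_Q|P-Q|,
\]
up to this error. The drift \eqref{drift} contributes $\I D\ell_E\nabla_{z_j}H_0+O_*(\eps^{5/4})$. Regard $D={\rm const}\cdot e^{H_0}$ and $\ell_E$ for the moment as functions of the whole triple $Z$. Then the sum of these contributions is
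\[
\gamma_j\Delta Z_j=\I\nabla_{Z_j}(D\ell_E)+O_*(\eps^{5/4}),\qquad j=1,2,3 .
\]
This is a Hamiltonian increment in the variables $\gamma_j|Z_j|^2/2$ and $\arg Z_j$. The first three of these are $J_1$, $-J_1-J_3+O(\eps)$ and $J_3$. Passing to the relative angles gives \eqref{kick}. \qed

\subsection{The itinerary}

By \eqref{eta}, $(\tau,\eta)$ are coordinates on the set of $J$ with $|\sigma-\sigma_0|\le2c_1$. We want the cluster to grow while the relative size of the dipole stays fixed. That is, we want to follow the vector field $V(J)$ defined by
\begin{align}\label{V}
\dot\tau=e^\eta,\qquad\dot\eta=0 .
\end{align}
All members of a family must share one itinerary, so we cannot correct their errors one by one. For this reason we match the first derivatives of $V$ as well as its value. The errors will then grow only polynomially.

\begin{lem}\label{choice}
There are $c_0,c_1>0$ such that the following holds for large $m$. For each reference state there are eight clear segments $E$ starting at the vertex $z_2$, and weights $a_E\ge0$ with $\sum a_E\sim1$, such that for $F=D\sum a_E\ell_E$ the field $\partial_\phi F+V$ vanishes at the reference state together with its first derivatives in $(J,\phi)$.
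\end{lem}

\pf We have $J_j=r_2^2\iota_j(\sigma)$ with $\iota_1=(1+e^{2\sigma})^{-1}$ and $\iota_3=1-\iota_1$. Hence
\[
V_j=Dr_2\,g_j(\sigma),\qquad g_j=2\iota_j-4\iota_j'/w' .
\]
Near $\sigma_0$ the functions $g_j$ are bounded in $C^1$ and $g_j\ge1/4$.

Fix $j\in\{1,3\}$. The segments from $z_2$ to the $j$-th polygon correspond to the angles $\psi\in\phi_j+\frac{2\pi}m\mathbb Z$. For each of them,
\[
\partial_{\phi_j}\ell_E=r_2r_j\sin\psi/\ell_E=:r_2f(\sigma,\psi),
\]
and $r_2|f|$ is the distance from the origin to the line through $E$. We must write $-(g_j,g_j',0)$ as a combination, with bounded nonnegative weights, of the vectors
\[
{\bf f}(\psi)=(f,\partial_\sigma f,\partial_\psi f)
\]
belonging to four clear segments. The lower bound for the sum of the weights then follows from $g_j\ge1/4$.

Normalize $r_2=1$, and let $r<r'$ be the two numbers $r_2,r_j$. First take $\sigma=\sigma_0$. Let $b=1/2$ if $j=1$ and $b=9/10$ if $j=3$. In both cases $b<r$, and in the second case $b>r_1$. The equation $f=b$ has two solutions in $(0,\pi)$, namely
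\begin{align}\label{psi}
\psi_\mp=\arccos(xr/r')\mp\arccos x,\qquad x=f/r .
\end{align}
They correspond to the near and the far intersection of a line from the outer circle with the inner circle. Put $a=(r^2-b^2)^{1/2}<a'=(r'^2-b^2)^{1/2}$. Differentiating \eqref{psi}, we find
\[
\partial_\psi x=\Big(\pm\frac ra-\frac r{a'}\Big)^{-1},\qquad\partial_\sigma x=\frac b{a'}\,\frac{d\log(r/r')}{d\sigma}\,\partial_\psi x\qquad\mbox{at }\psi_\mp ,
\]
and $d\log(r/r')/d\sigma\ne0$. So $\partial_\psi f$ has opposite signs at $\psi_-$ and $\psi_+$, and $\partial_\sigma f$ has different values there.

As $f$ is odd in $\psi$, we have ${\bf f}(\psi)+{\bf f}(-\psi)=(0,0,2\partial_\psi f)$. Hence the convex cone generated by ${\bf f}(\pm\psi_-)$ and ${\bf f}(\pm\psi_+)$ contains the whole third axis. Modulo this axis, it contains two linearly independent vectors and their negatives. So the cone is $\R^3$. This property, with bounded weights, survives small changes of $\sigma$ and of the four angles, and this fixes $c_1$.

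It remains to find clear segments within $O(1/m)$ of these angles. All of them stay away from the origin and from the third polygon, and they meet the two circles transversally at their endpoints. Near $\pm\psi_-$ there is no further intersection, so they are clear for small $c_0$. Near $\pm\psi_+$ the segment crosses the inner circle once more, transversally, at the angular distance $2\arccos|x|$ from its inner endpoint. The derivative of this angle in $|\psi|$ is close to $2a'/(a+a')$, which lies strictly between $1$ and $2$. Therefore, for at least one of two consecutive vertices, the angle has distance at least $c/m$ from $\frac{2\pi}m\mathbb Z$. That segment is clear. \qed

\noindent{\bf Proof of Proposition \ref{expand}.} Put $h=\eps^{1/2}$ and $S=\eps^{-1/2}$, so that $h=S\eps$. For $0\le kh\le c_1m/10$, let $\bar J^k$ be the point with $\tau=kh$ and $\eta=\log\eps$, and let $L_k=e^{kh}$. By \eqref{eta}, $|\sigma-\sigma_0|\le c_1$ at these points. The time $S$ map of $V$ takes $\bar J^k$ to $\bar J^{k+1}$. Starting with $\bar\phi^0=0$, let $F_k$ be given by Lemma \ref{choice} for the reference state $(\bar J^k,\bar\phi^k)$, and set
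\[
\bar\phi^{k+1}=\bar\phi^k+S\,\partial_JF_k(\bar J^k,\bar\phi^k).
\]
The $k$-th block of the itinerary consists of $\lfloor Sa_E/2\rfloor$ round trips along each of the eight segments $E$ which define $F_k$. Every round trip starts and ends at $z_2$.

We claim that for each $k$ there is a family, aimed at $z_2$, which has completed the blocks $0,\dots,k-1$, and whose states $(J^k,\phi^k)$ satisfy
\begin{align}\label{ind}
L_k^{-2}|x_k|+|y_k|\le\eps^{1/5},\qquad x_k=J^k-\bar J^k,\quad y_k=\phi^k-\bar\phi^k .
\end{align}
This holds for $k=0$. Assume it up to $k$. A block has $O(S)$ flights, and by \eqref{kick} they move the state by $O_*(h)$ in total. So the states remain within $m^{-2}$ of $(\bar J^k,\bar\phi^k)$, and Lemma \ref{flight} applies to each flight in turn. Summing \eqref{kick}, we get
\begin{align*}
J^{k+1}&=J^k-S\,\partial_\phi F_k(J^k,\phi^k)+O_*(h\eps^{1/4}L_k^2),\\
\phi^{k+1}&=\phi^k+S\,\partial_JF_k(J^k,\phi^k)+O_*(h\eps^{1/4}).
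\end{align*}
The errors from rounding and from freezing the state during the block are $O_*(h^2)$ in scaled variables, and have been absorbed.

Expand these relations about the reference state. The quadratic remainders are $O_*(h\eps^{2/5})$ in scaled variables. By Lemma \ref{choice}, at the reference state $-\partial_\phi F_k$ has value $V$, derivative $V'$ in $J$, and derivative zero in $\phi$. By the symmetry of second derivatives, the derivative of $\partial_JF_k$ in $\phi$ is $-(V')^{\top}$. Let $U_k$ be the differential at $\bar J^k$ of the time $S$ map of $V$. Then $U_k={\rm Id}+SV'+O_*(h^2)$, and so
\begin{align}
x_{k+1}&=U_kx_k+O_*(h\eps^{1/4}L_k^2),\label{xk}\\
y_{k+1}&=(U_k^{-1})^{\top}y_k+O_*\big(h\eps^{1/4}+hL_k^{-2}|x_k|\big).\label{yk}
\end{align}

By \eqref{V}, in the coordinates $(\tau,\eta)$ the product $U_k\cdots U_i$ is the matrix
\[
\begin{pmatrix}1&(k+1-i)h\\0&1\end{pmatrix},
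\]
whose entries are $O(m)$. By \eqref{eta}, the matrix $r_2^{-2}\,\partial J/\partial(\tau,\eta)$ and its inverse are $O(m)$ too. Therefore
\[
\|U_k\cdots U_i\|=O_*(L_{k+1}^2/L_i^2),\qquad\|(U_k\cdots U_i)^{-1}\|=O_*(L_i^2/L_{k+1}^2).
\]
There are at most $m/h$ blocks. Summation of \eqref{xk} gives $L_i^{-2}|x_i|=O_*(\eps^{1/4})$ for all $i\le k+1$. Summation of \eqref{yk} then gives $|y_{k+1}|=O_*(\eps^{1/4})$. By the choice of $A$, this proves \eqref{ind} for $k+1$.

The $k$-th block lasts $(1+o(1))SF_k\sim hL_k^2$. Hence $t\sim L_k^2$ during this block. By Lemma \ref{flight} all mutual distances lie between $c\eps\sqrt t$ and $C\sqrt t$, so \eqref{S} holds with strict inequalities throughout, as anticipated. Any $\beta$ in the last interval, with its last time $T$, has the required properties. \qed

\subsection{Proof of Theorem \ref{main}: $n=2$}

Let $v$ and $T$ be as in Proposition \ref{expand}. The field
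\begin{align}\label{U}
U(t,x)=\nu^{-1}v(1+t/\nu,x)
\end{align}
solves \eqref{NS}. Its datum is $U_0=\nu^{-1}\sum\gamma_j(K*G_\nu)(\cdot-z_j^0)$, where $|z_j^0|\le2$, $\sum\gamma_j=0$ and $\sum\gamma_jz_j^0=0$. Therefore
\begin{align}\label{U0}
|U_0(x)|+|\nabla U_0(x)|\le\nu^{-3}(1+|x|)^{-3}.
\end{align}
Put $N^2=\nu(T-1)$ and
\[
u(t,x)=NU\big(N^2t,Nx+z_1(T)\big).
\]
Note that $\nu^{-1}$ is a fixed power of $m$, whereas $N\ge e^{cm}$.

By \eqref{U0} and Bernstein's inequalities, $\|u(0)\|_p\lesssim\nu^{-3}N^{1-2/p}$ and
\[
\|\triangle_ju(0)\|_p\lesssim\nu^{-3}N^{1-2/p}\min\big\{(2^j/N)^{2-2/p},\,N/2^j\big\}.
\]
For $2/p-2<s<2/p-1$ it follows that
\[
\|u(0)\|_{B^s_{p,1}}\le C_{s,p}\,\nu^{-3}N^{s+1-2/p}\to0 .
\]
Smaller $s$ and larger $q$ follow by embedding. This is \eqref{small}.

The vorticity of $u(1)$ is $2\pi\nu^{-1}\sum\gamma_j\tilde\rho_j$, where $\tilde\rho_j(x)=N^2\rho_j(T,Nx+z_1(T))$. By \eqref{conc}, the density belonging to $z_1$ has second moment at most $5\nu T/N^2\le6$. So it has mass at least $5/8$ in $|x|\le4$. By \eqref{S} and \eqref{conc}, each of the other densities has mass at most $\nu^{10}$ in $|x|\le5$. Take a smooth $\chi$ with $1_{|x|\le4}\le\chi\le1_{|x|\le5}$, and let $\varphi=(\partial_2\chi,-\partial_1\chi)$. Then
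\[
\int u(1)\cdot\varphi\,dx=\int\chi\,{\rm curl}\,u(1)\,dx\ge\nu^{-1}\to\infty .
\]

Finally, cut off the stream function of $u(0)$ far from the origin. This gives data in $C_c^\infty$ which are as close as we wish to $u(0)$ in $W^{1,1}\cap W^{1,\infty}$. The planar solution map is continuous in $L^2$. So we can choose such a datum $u_0^m$, within distance $1/m$, without affecting \eqref{small} or \eqref{large}. \qed

\section{Proof of Theorem \ref{main}: $n\ge3$}\label{sect3}

We use slowly varying data, as in Chemin and Gallagher \cite{CG}. Fix $m$ and write $x=(x_h,x')\in\R^2\times\R^{n-2}$. For $a\in[0,1]$, let $v(t,x_h;a)$ and $\pi(t,x_h;a)$ be the planar velocity and pressure with the datum $au_0^m$ from Section \ref{sect2}. They vanish for $a=0$ and depend smoothly on $a$, with values in $C([0,1];H^k(\R^2))$ for every $k$.

Let $\theta\in C_c^\infty(\R^{n-2})$ take values in $[0,1]$ and equal $1$ near $0$. For $0<\delta\le1$ put
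\[
v^\delta=\big(v(t,x_h;\theta(\delta x')),0\big),\qquad\pi^\delta=\pi(t,x_h;\theta(\delta x')).
\]
The field $v^\delta$ is divergence free and bounded uniformly in $\delta$, and $v^\delta(0)\in C_c^\infty(\R^n)$. It solves NS with the force $f^\delta=(-\Delta_{x'}v^\delta_h,\nabla_{x'}\pi^\delta)$, which satisfies
\[
\sup_{t\le1}\|f^\delta(t)\|_{2n}\le C_m\delta^{1-(n-2)/(2n)}\le C_m\delta^{1/2}.
\]

We look for the solution with datum $v^\delta(0)$ in the form $v^\delta+w$. With the Leray projection $\mathbb P$, the equation for $w$ is
\[
w(t)=-\int_0^te^{(t-s)\Delta}\mathbb P\big[{\rm div}(v^\delta\otimes w+w\otimes v^\delta+w\otimes w)+f^\delta\big]ds .
\]
Hence
\[
\|w(t)\|_{2n}\le C_m\delta^{1/2}+C_m\int_0^t\Big((t-s)^{-1/2}\|w\|_{2n}+(t-s)^{-3/4}\|w\|_{2n}^2\Big)ds .
\]
By Gronwall's inequality and continuity, for small $\delta$ the smooth solution exists on $[0,1]$, and $\|w(1)\|_{2n}\le C_m\delta^{1/2}$. As $\delta\to0$, its value at time $1$ therefore converges in $L^{2n}_{\rm loc}$ to the planar solution, extended independently of $x'$.

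Take the test field $(\varphi(x_h)\theta(x'),0)$, and choose $\delta=\delta(m)$ small enough. This gives \eqref{large}. For a bump function $g$ on $\R^n$, the map $f\mapsto g(x)f(x_h)$ is bounded from $W^{k,p}(\R^2)$ to $W^{k,p}(\R^n)$ for all $k\in\mathbb Z$. By interpolation it is bounded between the corresponding Besov spaces. Applying this with $g=\chi_0(\cdot-y)\theta(\delta x')$, we see that the uniformly local norms of $v^\delta(0)$ are bounded by the planar norms of $u_0^m$, uniformly in $\delta$. So they tend to zero. \qed

\section{Other supercritical spaces and the decay of energy}\label{sect4}

In this section $n=2$. The proof of Theorem \ref{main} uses very little about the Besov norms. Since $\nu^{-3}=m^{600A}$ and $\log N\ge cm$, it applies to every translation invariant norm for which
\begin{align}\label{logsup}
\|Nf(N\cdot)\|_X\lesssim\big(\log(e+N)\big)^{-\alpha_0}\|f\|_{W^{1,1}\cap W^{1,\infty}}\quad(N\ge1),\qquad\alpha_0=600A+1 .
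\end{align}
So it is enough that $X$ be supercritical by a fixed power of the logarithm. Some such power is needed. To see this, let $\Pi_g$ be the Fourier projection onto $|\xi|\le g$, and put
\[
\|f\|_{X_\alpha}=\sup_{g\ge e}\,(\log g)^{-\alpha}\|\Pi_gf\|_2 .
\]

\begin{prop}\label{logs}
The origin is stable in $X_\alpha$ for $0\le\alpha\le1$. For $\alpha\ge\alpha_0$, the data of Theorem \ref{main} tend to zero in $X_\alpha$, so that the origin is unstable.
\end{prop}

\pf We have $\|\Pi_g(Nf(N\cdot))\|_2\lesssim\min\{\|f\|_2,\,g\|f\|_1/N\}$. This gives \eqref{logsup} for $\alpha\ge\alpha_0$.

For the stability we use Fourier splitting \cite{Sc,Wi}. Let $\mathcal E(t)=\|u(t)\|_2^2$. The energy identity and the Fourier transform of the integral equation give, for all $g>0$,
\begin{align}\label{split}
\mathcal E'\le-2g^2\big(\mathcal E-\|\Pi_gu\|_2^2\big),\qquad\|\Pi_gu(t)\|_2\le\|\Pi_gu_0\|_2+Cg^2\int_0^t\mathcal E\,ds .
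\end{align}
Let $u_0\in L^2$ and $\|u_0\|_{X_1}\le a/4$, with $a>0$ small. Write $\Lambda=\log(1/t)$. We claim that $\mathcal E(t)<a^2\Lambda^2$ for $0<t\le e^{-4}$. This holds for $t$ near $0$. At a first time of equality we would have $\mathcal E'\ge-2a^2\Lambda/t$ and $\int_0^t\mathcal E\le2a^2t\Lambda^2$. Choose $g^2=2/(t\Lambda)$. Then
\[
\|\Pi_gu\|_2\le a\Lambda/4+Ca^2\Lambda\le a\Lambda/2,
\]
and \eqref{split} gives $\mathcal E'\le-3a^2\Lambda/t$, a contradiction. Thus $\|u(1)\|_2\le4a$. This proves stability in $X_1$, and hence in $X_\alpha$ for $\alpha\le1$. \qed

We do not know the critical value of $\alpha$, nor the best exponent $c$ in Theorem \ref{life}, whose proof we now give.

\medskip
\noindent{\bf Proof of Theorem \ref{life}.} (i) Let $v$ be as in Proposition \ref{expand}. At $t=1$, each circle $|x|=r$ with $3/4\le r\le4/5$ encloses the inner polygon only. So $v$ has circulation $2\pi m(1+o(1))$ along it, and $\|v(1)\|_2^2\ge cm^2$. By \eqref{enst},
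\[
\frac d{dt}\|v\|_2^2=-2\nu\|{\rm curl}\,v\|_2^2\ge-Cm/t\qquad\mbox{on }[1,T].
\]
Hence $\|v(t)\|_2^2\ge(1-Cm^{-1/2})\|v(1)\|_2^2$ for $1\le t\le e^{\sqrt m}$.

Take $u(t,x)=NU(N^2t,Nx)$, with $U$ from \eqref{U} and now with $N=\nu^{-3}$. By \eqref{U0}, $\|u_0\|_1\le C$, and $R=\|u_0\|_2$ satisfies $m\le R\le C\nu^{-3}$. The bound $\|u(t)\|_2\ge(1-Cm^{-1/2})R$ holds for $t\le\nu^7(e^{\sqrt m}-1)$. Since $\nu^{-1}$ is a fixed power of $m$, this proves (i).

(ii) For $t\ge1$ take $g^2=c/(Rt)$ in \eqref{split}, with $c$ small. Then
\[
\|\Pi_gu\|_2\le CgR+Cg^2tR^2\le R/4 .
\]
As long as $\mathcal E\ge R^2/4$, it follows that $\mathcal E'\le-3cR/(8t)$. Since $\mathcal E(1)\le R^2$, this can last only while $\log t\le CR$. \qed

\end{document}
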